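\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\st}{st}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\renewcommand{\S}{\mathbb S}
\newcommand{\kk}{\mathsf k}
\newcommand{\sg}{\mathsf g}
\newcommand{\sT}{\mathsf t}
\newcommand{\sS}{\mathsf s}
\newcommand{\sy}{\mathsf y}
\newcommand{\op}{{\rm op}}

\title{Exact asymptotics of the graphical lasso}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The graphical lasso is a standard tool for estimating a Gaussian graphical model. Its high-dimensional theory consists of error bounds, which become vacuous when the sample size is proportional to the dimension and a positive fraction of the edges is present. In this paper we find the exact limit of the estimator in that regime, for every sampling ratio and every penalty level, when the true concentration matrix has independent off-diagonal entries. The limit has two descriptions. Each entry is a soft-thresholded Gaussian observation of the true entry. The spectrum is obtained by inverting the entropic link $K\mapsto aK-K^{-1}$ at a sum of random matrices. A convex program matches the two descriptions and determines their parameters uniquely. We obtain the limiting Kullback--Leibler loss, the false discovery proportion and the power, together with a data-driven correction that makes the estimation errors Gaussian.
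\end{abstract}

\section{Introduction}

Learning the graph of a Gaussian graphical model is a basic task of multivariate statistics. Given the sample covariance matrix $S_n$ of $n$ observations on $m$ variables, the usual method is the graphical lasso \cite{YL,BEA,FHT},
\begin{equation}\label{eq:glasso}
\widehat K\;=\;\arg\min_{K\succ0}\Big\{\tr(S_nK)-\log\det K+\frac{\lambda}{\sqrt m}\sum_{i\ne j}|K_{ij}|\Big\}.
\end{equation}
For a graph with $s$ edges, its squared Frobenius error is at most of order $(m+s)\log m/n$ \cite{RBLZ}. Under further conditions it recovers the graph \cite{RWRY}, and it can be debiased when the degrees are much smaller than $\sqrt n$ \cite{JG}. These results use a penalty that exceeds the noise level by a factor $\sqrt{\log m}$. They do not describe the estimator when $n$ is proportional to $m$ and the penalty is at the noise level. The graph selected from few observations has been explored numerically in \cite{BO}.

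For the lasso in regression, the corresponding problem was solved in \cite{BM}; see also \cite{TAH,MM}. That solution gave exact risks, the trade-off between false discoveries and power \cite{SBC}, and degrees-of-freedom corrections for inference \cite{JM,BZ}. It has been extended to rotationally invariant and nearly deterministic designs \cite{GAK,DSL}. All of these arguments use a design matrix that mixes the coordinates. Problem \eqref{eq:glasso} has no such matrix. Its loss acts on eigenvalues, its penalty acts on entries, and the two are coupled only through the unknown eigenvectors of $\widehat K$. Random matrix theory handles estimators that keep the sample eigenvectors \cite{LP}, which excludes \eqref{eq:glasso}. A similar coupling appears in the Lov\'asz number of a random graph, whose leading constant was found only recently, by graph matrix expansions \cite{PX}. We know of no earlier exact limit for the graphical lasso in the proportional regime.

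\medskip\noindent\textbf{Main goals of this paper:} We have two aims.
\begin{enumerate}
\item[(i)] To find the limiting law of the entries of $\widehat K$, its limiting spectrum and its limiting loss, including the case $n<m$.
\item[(ii)] To derive from these limits the error rates of edge selection and a debiasing formula.
\end{enumerate}

\noindent\textbf{The two descriptions (informal):} As in Zwiernik \cite{Z}, the gradient of a convex spectral function is a coordinate system on the positive definite cone. We use $K\mapsto aK-K^{-1}$, which coincides with one of the links proposed there and maps the cone onto all symmetric matrices. It turns out to be the right coordinate system for \eqref{eq:glasso}. Let $\widehat L=\widehat K^{-1}-S_n$ be the dual variable. For suitable $a,\alpha>0$, the matrix $a\widehat K-\widehat L$ behaves like an affine function of the truth plus a Wigner matrix independent of the data. Inverting the link gives the spectrum. At the same time, each entry of $\alpha\widehat K+\widehat L$ behaves like a multiple of the true entry plus Gaussian noise. Inverting this second map is soft thresholding, and gives the entries. The nonlinear part of each description supplies the noise of the other.

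\medskip\noindent\textbf{Method of proof:} We deform the $\ell_1$ penalty into a random quadratic one, for which the link gives the solution in closed form. The deformation is chosen so that three moments stay constant along it. The main technical step shows that a single entry sees the rest of the problem through a Gaussian field with deterministic parameters.

Several ingredients come from elsewhere. Splitting a nonlinearity into a linear part and an orthogonal remainder is the principle of vector approximate message passing \cite{RSF}. Removing one coordinate follows \cite{EK}, and our deformation is related to the interpolation method of \cite{BaM}. Solving fixed point equations through a convex program in Hilbert space was done for regression in \cite{BK}. Section~\ref{sec:remove} uses a form of restricted strong convexity \cite{NW}.

The paper proceeds as follows. Section~\ref{sec:defs} fixes the model. Section~\ref{sec:limit} constructs the limit, and Section~\ref{sec:stat} states the main theorem and its statistical consequences. Sections~\ref{sec:entry}--\ref{sec:remove} contain the proof. Section~\ref{sec:disc} discusses what is left open. The standard results that we use are stated in Appendix~\ref{app}.

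\section{Preliminaries and definitions}\label{sec:defs}

Write $\S^m$ for the symmetric $m\times m$ matrices and $\S^m_+$ for the positive definite ones. The Frobenius, operator and nuclear norms are $\|\cdot\|_F$, $\|\cdot\|_\op$ and $\|\cdot\|_*$. The letter $e$ ranges over the $N=\binom m2$ pairs $i<j$. Constants $C$ do not depend on $m$.

\subsection{The model}
We use the analogue of the independent signal model for the lasso. Let $\vartheta:\R\to\R$ be odd and smooth, with $\vartheta$ and each of its derivatives bounded. Let $\theta$ be the image of a standard Gaussian variable under $\vartheta$, and suppose $v=\E\theta^2>0$.
\begin{enumerate}
\item[]{\sc Assumption 1:} The true concentration matrix is $K_0=\kappa I+\Theta/\sqrt m$, where $\kappa>2\sqrt v$. The matrix $\Theta\in\S^m$ has zero diagonal, and the $\Theta_e$ are independent copies of $\theta$.
\item[]{\sc Assumption 2:} The observations are independent $N(0,\Sigma_0)$ vectors with $\Sigma_0=K_0^{-1}$. We have $n/m\to\delta\in(0,\infty)$, and $\lambda>0$ is fixed.
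\end{enumerate}
The matrix $K_0$ is positive definite with probability tending to one, and we work on this event. The minimizer \eqref{eq:glasso} then exists and is unique almost surely \cite{RWRY}. It is characterized by the conditions
\begin{equation}\label{eq:kkt}
\widehat L_{ii}=0,\qquad \widehat Y_e\in\lambda\,\partial|\widehat X_e|,\qquad\text{where }\ \widehat X=\sqrt m\,\widehat K,\quad \widehat Y=\sqrt m\,\widehat L .
\end{equation}

\begin{ex}
If $\vartheta$ vanishes on an interval, the true graph is an Erd\H os--R\'enyi graph with edge probability $\P(\theta\ne0)<1$. Signal and noise are both of order $m^{-1/2}$ in each entry. The empty graph, $v=0$, is covered as well, after deleting all terms involving $\theta$ and the parameters $b,\beta$ below.
\end{ex}

\subsection{The entropic link}
For $a>0$, the gradient of $\frac a2\tr K^2-\log\det K$ is $aK-K^{-1}$. By \cite[Proposition~9.1]{Z} this is a bijection from $\S^m_+$ to $\S^m$. Its inverse applies the function
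\[
\varphi_a(u)=\frac{u+\sqrt{u^2+4a}}{2a}
\]
to the eigenvalues. Its entrywise counterpart is soft thresholding, $\st(\xi)={\rm sign}(\xi)(|\xi|-\lambda)_+$. For $\alpha>0$,
\begin{equation}\label{eq:soft}
y\in\lambda\,\partial|x|\quad\Longleftrightarrow\quad x=\st(\alpha x+y)/\alpha .
\end{equation}

Limits of spectra are described by free random variables with trace $\tau$; see \cite{AGZ}. Let $\sT,\sg,\mathsf w$ be free. The first two are semicircular with variances $v$ and $1$, and $\mathsf w$ has the Marchenko--Pastur law with mean $1$ and variance $1/\delta$. The limits of $K_0$ and $S_n$ are
\[
\kk_0=\kappa+\sT,\qquad \sS=\kk_0^{-1/2}\,\mathsf w\,\kk_0^{-1/2}.
\]
Throughout, $Z$ is a standard Gaussian variable independent of $\theta$.

\section{The limiting problem}\label{sec:limit}

Given real parameters $(a,b,c,d)$ and $(\alpha,\beta,\gamma)$ with $a,c,\alpha,\gamma>0$, put $\chi=1/(a+\alpha)$ and
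\begin{equation}\label{eq:desc}
\kk=\varphi_a(d+b\sT+c\sg-\sS),\qquad \xi=\beta\theta+\gamma Z,\qquad x=\st(\xi)/\alpha,\qquad y=\xi-\alpha x .
\end{equation}

\begin{defn}
The parameters are \emph{matched} if $d=a\tau(\kk)$ and
\begin{equation}\label{eq:match}
\begin{aligned}
\tau(\kk\sg)/c&=\E(xZ)/\gamma=\chi,\\
\tau(\kk\sT)&=\E(x\theta)=\chi(b+\beta)v,\\
\tau(\kk^2)-\tau(\kk)^2&=\E x^2=\chi^2\{(b+\beta)^2v+c^2+\gamma^2\}.
\end{aligned}
\end{equation}
\end{defn}

These seven equations are the optimality conditions of a convex program. Let $\mathcal H$ be the self-adjoint part of the $L^2$ space generated by $\sT,\sg,\mathsf w$. For $\kk\in\mathcal H$ and $x\in L^2(\theta,Z)$, take the orthogonal decompositions
\[
\kk=\bar k+\mu\sT+r\sg+\kk^\perp,\qquad x=\mu'\theta+r'Z+x^\perp ,
\]
and consider the problem
\begin{equation}\label{eq:prog}
\begin{aligned}
\text{minimize}\quad&\tau(\sS\kk)-\tau(\log\kk)+\lambda\E|x|\\
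\text{subject to}\quad&\mu=\mu',\quad \|\kk^\perp\|_2\le r',\quad \|x^\perp\|_2\le r .
\end{aligned}
\end{equation}
Here $-\tau(\log\kk)=+\infty$ unless $\kk$ is positive with trivial kernel. By (A1) in the appendix, this function is closed and strictly convex, and its only possible subgradient is $-\kk^{-1}$.

\begin{prop}\label{prop:match}
There is exactly one matched set of parameters.
\end{prop}

\begin{proof}
\emph{A minimizer exists.} Let $(\kk,x)$ be feasible with $\kk\ge0$. Since $\sg\le2$, we have $r\le2\bar k$. Truncating $Z$ gives $|\mu|+r'\le\epsilon\|x\|_2+C_\epsilon\E|x|$ for every $\epsilon>0$. Also $\|x\|_2\le\sqrt v|\mu|+r'+r$. Thus, for small $\epsilon$,
\[
|\mu|+r'\le C\epsilon\bar k+C_\epsilon\E|x| .
\]
Because $\tau(\sS\sg)=0$, it follows that
\[
\tau(\sS\kk)\ge\tau(\sS)\bar k-C(|\mu|+r')\ge\tfrac12\tau(\sS)\bar k-C\E|x| .
\]
Take a convex combination of this bound and the bound $\tau(\sS\kk)\ge0$, and use $\tau(\log\kk)\le\log\bar k$. The objective is then at least $C^{-1}(\bar k+\E|x|)-\log\bar k$. So the feasible sublevel sets are bounded in $L^2$, and a minimizer exists by weak compactness.

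The point $(3+\sg,Z)$ is strictly feasible. Hence there are multipliers $\ell_0\in\R$ and $\ell_1,\ell_2\ge0$, satisfying complementary slackness, such that
\begin{equation}\label{eq:mult}
\sy:=\kk^{-1}-\sS=\ell_1\mathsf z-\ell_2\sg-\ell_0\sT,\qquad y:=\ell_1Z-\ell_2z-\ell_0\theta\in\lambda\,\partial|x| .
\end{equation}
Here $\mathsf z$ and $z$ are subgradients of the norm at $\kk^\perp$ and $x^\perp$, within the corresponding orthogonal complements.

\emph{The minimizer is not degenerate.} Since $\mathsf w$ is nonconstant and free from $(\sT,\sg)$, the element $\sS$ is not a function of $(\sT,\sg)$. Therefore
\begin{equation}\label{eq:notboth}
r'\text{ and }\ell_1\text{ do not both vanish.}
\end{equation}
Indeed, otherwise $\kk^\perp=0$ and $\sS=\kk^{-1}+\ell_2\sg+\ell_0\sT$.

Let a check denote the automorphism that changes the sign of $\sg$. By \eqref{eq:mult} and the monotonicity of subgradients,
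\[
0\le\tau\{(\kk-\check\kk)(\check\sy-\sy)\}\le4r\ell_2 ,
\]
and the first inequality is strict unless $\kk=\check\kk$. Suppose $r\ell_2=0$. Then $\kk=\check\kk$ and $\sy=\check\sy$, so $r=\ell_2=0$. As $y$ is bounded, $\ell_1=0$, and $y$ is a function of $\theta$. Moreover $x=\mu\theta+r'Z$ with $r'>0$ by \eqref{eq:notboth}. But then $y=\lambda\,{\rm sign}(x)$ is not a function of $\theta$. This contradiction shows that $r,\ell_2>0$, and so $\|x^\perp\|_2=r$.

Put $\alpha=\ell_2/r$. Then $\alpha x+y=\beta\theta+\gamma Z=\xi$, where $\beta=\alpha\mu-\ell_0$ and $\gamma=\alpha r'+\ell_1$. By \eqref{eq:notboth}, $\gamma>0$. By \eqref{eq:soft}, $x=\st(\xi)/\alpha$. Gaussian integration by parts gives
\[
\alpha r'=\gamma\,\P(|\xi|>\lambda)>0,\qquad \ell_1=\gamma\,\P(|\xi|\le\lambda)>0 .
\]
So $\|\kk^\perp\|_2=r'$. With $a=\ell_1/r'$, the first equation in \eqref{eq:mult} becomes
\[
a\kk-\kk^{-1}=d+b\sT+c\sg-\sS,\qquad d=a\bar k,\quad b=a\mu+\ell_0,\quad c=ar+\ell_2 .
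\]
This is \eqref{eq:desc}. We have $r=\chi c$, $r'=\chi\gamma$ and $\mu=\chi(b+\beta)$, and the three constraints, which hold with equality, are \eqref{eq:match}.

\emph{Uniqueness.} Conversely, matched parameters give a feasible point satisfying \eqref{eq:mult}, with $\ell_1=ar'$, $\ell_2=\alpha r$ and $\ell_0=b-a\mu$. This point is a minimizer, so $\kk$ is unique by strict convexity. The element $\kk$ determines $\bar k,\mu,r$ and $r'=\|\kk^\perp\|_2$. Through $\sy$ it determines the multipliers, and hence all the parameters.
\end{proof}

From now on the parameters are matched, and $\kk,\xi,x,y$ are as in \eqref{eq:desc}. The spectrum of $\kk$ is a compact subset of $(0,\infty)$. The first line of \eqref{eq:match} gives
\[
q:=\P(|\xi|>\lambda)=\alpha\chi\in(0,1).
\]

\section{Statistical analysis}\label{sec:stat}

We can now state the main result.

\begin{thm}\label{th:main}
Under Assumptions 1 and 2, the following limits hold in probability.
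\begin{enumerate}
\item[(a)] For every continuous $\psi:\R^3\to\R$ of at most linear growth,
\[
\frac1N\sum_e\psi(\Theta_e,\widehat X_e,\widehat Y_e)\;\to\;\E\psi(\theta,x,y).
\]
\item[(b)] The empirical eigenvalue distribution of $\widehat K$ converges weakly to the law of $\kk$.
\item[(c)] The Kullback--Leibler loss satisfies
\[
\frac1m\big\{\tr(\Sigma_0\widehat K)-\log\det(\Sigma_0\widehat K)-m\big\}\;\to\;\tau(\kk_0^{-1}\kk)-\tau(\log\kk)+\tau(\log\kk_0)-1 .
\]
\end{enumerate}
\end{thm}

The proof occupies Sections~\ref{sec:entry}--\ref{sec:remove}. Although selecting an edge is a discontinuous operation, the theorem determines the error rates of the selected graph.

\begin{cor}\label{cor:fdp}
The fraction $\widehat q$ of selected pairs converges to $q$ in probability. The false discovery proportion and the power converge to
\[
\frac{\P(\theta=0)\,\P(\gamma|Z|>\lambda)}{q}\qquad\text{and}\qquad\P(|\beta\theta+\gamma Z|>\lambda\mid\theta\ne0).
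\]
\end{cor}

\begin{proof}
By \eqref{eq:kkt} and \eqref{eq:soft}, the pair $e$ is selected if and only if $|\alpha\widehat X_e+\widehat Y_e|>\lambda$. The limit $\xi$ has a density, so part (a) applies to this indicator. The indicator of $\Theta_e=0$ can be replaced by a continuous function. Indeed, by the law of large numbers, the fraction of pairs with $0<|\Theta_e|<\epsilon$ vanishes as $m\to\infty$ and then $\epsilon\to0$.
\end{proof}

The combination of $\widehat K$ and $\widehat L$ that has Gaussian errors can be computed without knowing $\kappa$, $\delta$ or the law of $\theta$.

\begin{cor}
Let $\hat k_1,\dots,\hat k_m$ be the eigenvalues of $\widehat K$. Define $\hat a>0$ and $\hat\alpha$ by
\[
\frac1{m^2}\sum_{i,j}\frac1{1+\hat a\hat k_i\hat k_j}=\widehat q,\qquad \hat\alpha=\frac{\hat a\,\widehat q}{1-\widehat q}.
\]
Then $\hat\alpha\to\alpha$ in probability. The empirical law of the pairs $\big(\Theta_e,\sqrt m(\hat\alpha\widehat K+\widehat K^{-1}-S_n)_e\big)$ converges weakly, in probability, to the law of $(\theta,\beta\theta+\gamma Z)$.
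\end{cor}

\begin{proof}
The divided difference of $\varphi_a$ between the points with images $k,k'$ is $kk'/(1+akk')$. Let $\nu$ be the law of $\kk$. By (A5) and \eqref{eq:match}, $\chi=\iint kk'/(1+akk')\,d\nu\,d\nu$. Hence
\[
q=1-a\chi=\iint\frac{d\nu(k)\,d\nu(k')}{1+akk'} .
\]
For fixed $\nu$ the right side is strictly decreasing in $a$. So $\hat a\to a$ by part (b) and Corollary~\ref{cor:fdp}. Since $\alpha=aq/(1-q)$, part (a) completes the proof.
\end{proof}

\section{A single entry in a regular problem}\label{sec:entry}

\subsection{Regular problems}
We write all the randomness as one standard Gaussian vector $\omega=(G,(\omega_e)_e)$. Here $G\in\R^{n\times m}$, and the data matrix is $GK_0^{-1/2}$. Each $\omega_e=(\omega_e',\zeta_e)\in\R^2$ consists of the seed of $\Theta_e=\vartheta(\omega'_e)$ and an auxiliary variable $\zeta_e$. We write $\omega_0=(\omega'_0,\zeta)$ for a copy independent of $Z$, and take $\theta=\vartheta(\omega_0')$.

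Choose smooth compactly supported functions $\phi_1,\phi_2$ such that $\phi_1(z)=(\kappa+z)^{-1/2}$ near $[-2\sqrt v,2\sqrt v]$ and $\phi_2(z)=z$ near $[0,(1+\delta^{-1/2})^2]$. Put
\[
\Sigma=\phi_1(\Theta/\sqrt m)^2,\qquad S=\phi_1(\Theta/\sqrt m)\,\phi_2(G^\top G/n)\,\phi_1(\Theta/\sqrt m).
\]
By (A5), $\Sigma=\Sigma_0$ and $S=S_n$ with probability tending to one. We give $\S^m$ the inner product $\frac12\tr(AB)$, with norm $|\cdot|$, so that the entries $X_e$ are orthonormal coordinates.

\begin{defn}
A \emph{regular problem} is the minimization over $X\in\S^m$ of
\begin{equation}\label{eq:reg}
\mathcal E(X)=\frac m2\tr\{(S+u\Sigma)K+f(K)\}+\sum_e\rho(X_e,\omega_e),\qquad K=X/\sqrt m,
\end{equation}
where $|u|\le1$ and the smooth functions $f,\rho$ satisfy the following conditions.
\begin{enumerate}
\item[(i)] $C^{-1}\le f''\le C$ and $|f'(0)|+|f'''|\le C$.
\item[(ii)] $\rho$ is convex in $x$, and $\rho(-x,-\omega_0)=\rho(x,\omega_0)$.
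\item[(iii)] The first and second derivatives of $\rho'=\partial_x\rho$ in $(x,\omega_0)$ are bounded by $C$.
\end{enumerate}
\end{defn}

Conjugation by a signed permutation matrix acts on $\omega$ and preserves its law. The minimizer is equivariant under this action. In particular, its off-diagonal entries are centred and identically distributed. Strong convexity gives $\E|X|^2\le CN$.

\subsection{The Gaussian field}
For $p=(p_1,p_2,p_3)$ with $p_1>0$, let $x_p$ be the minimizer of the scalar function
\begin{equation}\label{eq:scalar}
\tfrac12p_1x^2-(p_2\theta+p_3Z)x+\rho(x,\omega_0).
\end{equation}

\begin{lem}\label{lem:cav}
Let $X$ solve a regular problem. Then $X$ is a $C$-Lipschitz function of $\omega$. There are deterministic $p_m$, in a fixed compact subset of $(0,\infty)\times\R\times[0,\infty)$, such that
\[
\E\psi(X_e,\omega_e)-\E\psi(x_{p_m},\omega_0)\to0
\]
for every continuous $\psi$ of polynomial growth. The convergence is uniform over regular problems with a given constant, and over locally equicontinuous families of $\psi$ with a common polynomial bound.
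\end{lem}

\begin{proof}
\emph{Step 1: a contraction.} Fix $\eta>0$ with $\eta\rho''\le1$, and let $J$ be the inverse of the link $k\mapsto k+\eta f'(k)$. The optimality condition is
\begin{equation}\label{eq:fix}
X=\Gamma(U,\Theta,G):=\sqrt m\,J\big(U/\sqrt m-\eta(S+u\Sigma)\big),
\end{equation}
where $U_e=X_e-\eta\rho'(X_e,\omega_e)$ and $U_{ii}=X_{ii}$. By (A1),
\begin{equation}\label{eq:flat}
\|\nabla\Gamma\|\le C,\qquad\|\nabla^2\Gamma\|\le Cm^{-1/2}.
\end{equation}
The operator $A=\partial_U\Gamma$ is symmetric, with spectrum in $[C^{-1},1-C^{-1}]$. The map $X\mapsto U$ is $1$-Lipschitz. So \eqref{eq:fix} is a contraction, and $X$ is $C$-Lipschitz in $\omega$. By (A2), $X_e$ is sub-Gaussian.

Fix $e$. For $s\in\R^2$, consider \eqref{eq:fix} with $(U_e,\Theta_e)$ replaced by $s$. Its solution $X(s)$ does not involve $\omega_e$ and is $C$-Lipschitz in $(\omega,s)$. We recover $X$ by taking $s=(U_e,\Theta_e)$. Write $Q(s)=X(s)_e$.

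In this modified system, let $B=\partial_\Theta\Gamma$, and let $D$ be the derivative of $X\mapsto U$. The operator $D$ is diagonal, with $0\preceq D\preceq I$. It equals $0$ at the coordinate $e$ and $1$ at the diagonal coordinates. The vector of its diagonal entries is $C$-Lipschitz in $(\omega,s)$. Put
\[
R=(I-AD)^{-1}A,\qquad R'=(I-AD)^{-1}B,\qquad \Lambda(s)=\max_{e'\ne e}\big(|R_{ee'}|+|R'_{ee'}|\big).
\]

\emph{Step 2: $\Lambda(0)\to0$ in probability.} Take $s=0$. Call $(AD)^kA$ and $(AD)^kB$ the words of length $k$. They have bounded operator norms. Let $\Lambda_k$ be the maximum of $|W_{e'e''}|$ over words $W$ of length at most $k$ and distinct pairs $e',e''$. Put $\Lambda_{-1}=0$. The modified system is still equivariant under sign changes. Some sign change reverses exactly one of $e',e''$, and so $\E W_{e'e''}=0$.

Differentiate $W_{e'e''}$, for a word of length $k$, in a unit direction of $\omega$. By \eqref{eq:flat}, each factor $A$ or $B$ contributes $O(m^{-1/2})$. Each factor $D$ contributes
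\[
\sum_lW'_{e'l}\,\dot D_l\,W''_{le''},
\]
where $W',W''$ are shorter words, $l$ ranges over pairs, and $\sum_l\dot D_l^2\le C$. Every $l$ differs from $e'$ or from $e''$. So one of the two word entries is at most $\Lambda_{k-1}$, and the sum is at most $C\Lambda_{k-1}$ by the Cauchy--Schwarz inequality. Thus
\[
|\nabla W_{e'e''}|\le C_k(m^{-1/2}+\Lambda_{k-1}).
\]
Apply the $L^j$ Poincar\'e inequality (A2), and bound the maximum of the $O(km^4)$ entries by their $\ell_j$ norm. This gives
\[
\|\Lambda_k\|_{L^j}\le C_{k,j}\,m^{4/j}\big(m^{-1/2}+\|\Lambda_{k-1}\|_{L^j}\big).
\]
By induction, $\|\Lambda_k\|_{L^j}\le C_{k,j}m^{4(k+1)/j-1/2}$, which tends to zero for $j>8(k+1)$. The Neumann series for $R$ and $R'$ converge geometrically in operator norm, uniformly in $m$. The claim follows. As $\Lambda(0)$ is bounded, it also tends to zero in $L^4$.

\emph{Step 3: $Q$ is almost affine.} Differentiate \eqref{eq:fix} twice, along unit directions in $(\omega,s)$. The second derivative of $\Gamma$ contributes $O(m^{-1/2})$ to $Q$. The remaining terms are $\sum_{e'\ne e}(R_{ee'}g_{e'}+R'_{ee'}g'_{e'})$, where $g_{e'}$ and $g_{e'}'$ come from the second derivatives of the entrywise maps defining $U_{e'}$ and $\Theta_{e'}$. Each of these is bounded by a product of first derivatives of $(X_{e'},\omega_{e'})$. Hence $\sum_{e'}(|g_{e'}|+|g'_{e'}|)\le C$, and
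\begin{equation}\label{eq:hess}
\|\nabla^2_{\omega,s}Q\|\le C\big(m^{-1/2}+\Lambda(s)\big).
\end{equation}
Similarly, the derivatives of $R$ and $R'$ along $s$ are $R\dot DR$ and $R\dot DR'$, up to errors of norm $O(m^{-1/2})$. Since $\dot D_e=0$, their entries in row $e$ are at most $C(m^{-1/2}+\Lambda(s))$. Gronwall's inequality gives
\[
\Lambda(s)\le \exp(C|s|)\big(\Lambda(0)+m^{-1/2}\big).
\]
So $Q(s)=Q(0)+R_{ee}s_1+R'_{ee}s_2+o_P(1)$ uniformly for bounded $s$, where $R,R'$ are evaluated at $s=0$.

\emph{Step 4: the limit.} By \eqref{eq:hess} and the Poincar\'e inequality, $R_{ee}=\partial_{s_1}Q$ and $R'_{ee}=\partial_{s_2}Q$ concentrate at their means $\varrho$ and $\varrho'$. The matrix $R^{-1}=A^{-1}-D$ is symmetric, has bounded norm, and dominates $C^{-1}I+\Pi_e$, where $\Pi_e$ projects on the coordinate $e$. Thus $\varrho\in[C^{-1},1-C^{-1}]$.

The variable $Q(0)$ is centred and independent of $\omega_e$, and its variance $\sigma^2$ is bounded. By \eqref{eq:hess} and (A3), its law is asymptotically $N(0,\sigma^2)$. This is trivially so along subsequences where $\sigma\to0$. Substituting $s=(U_e,\Theta_e)$, which is tight, we get
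\[
(1-\varrho)X_e+\eta\varrho\,\rho'(X_e,\omega_e)=\varrho'\Theta_e+Q(0)+o_P(1).
\]
This is the stationarity condition for \eqref{eq:scalar} with $p_m=(1-\varrho,\varrho',\sigma)/(\eta\varrho)$. Its solution is a Lipschitz function of the right side. Sub-Gaussian tails give the convergence of expectations. All bounds depend only on the constant of regularity.
\end{proof}

\section{Deforming the penalty}\label{sec:interp}

Fix an interval $I=[k_-,k_+]\subset(0,\infty)$ whose interior contains the spectrum of $\kk$. Fix a smooth function $f$ that satisfies condition (i) of regularity and equals $-\log$ on $I$. Let $K^f$ minimize
\[
\tr\{SK+f(K)\}+\frac\lambda{\sqrt m}\sum_{i\ne j}|K_{ij}|
\]
over $\S^m$. Put $L^f=-S-f'(K^f)$, $X^f=\sqrt mK^f$ and $Y^f=\sqrt mL^f$. These matrices satisfy the analogue of \eqref{eq:kkt}. They are equivariant, and $X^f,Y^f$ are $C$-Lipschitz in $\omega$ by strong convexity.

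\begin{prop}\label{prop:f}
The triple $(\Theta_e,X^f_e,Y^f_e)$ converges in law to $(\theta,x,y)$. For every smooth $\psi$ with bounded second and third derivatives,
\[
\tfrac1m\E\tr\psi(K^f)\to\tau(\psi(\kk)),\qquad\tfrac1m\E\tr(\Sigma K^f)\to\tau(\kk_0^{-1}\kk).
\]
\end{prop}

The rest of this section proves the proposition.

\subsection{The path}
Define $h(\xi,\theta)=\st(\xi)/q-\xi-b\theta$, so that $x=\chi(\xi+b\theta+h)$. At $\xi=\beta\theta+\gamma Z$, equations \eqref{eq:match} say that $\E hZ=\E h\theta=0$ and $\E h^2=c^2$.

Fix $t_0\in(0,1)$. Let $\st_\epsilon$ be a smooth odd mollification of $\st$, and put
\[
h_\epsilon=\st_\epsilon(\xi)/q_\epsilon-\xi-b_\epsilon\theta ,
\]
with $q_\epsilon,b_\epsilon$ chosen so that $\E h_\epsilon Z=\E h_\epsilon\theta=0$. As $\epsilon\to0$, we have $q_\epsilon\to q$, $b_\epsilon\to b$ and $c_\epsilon^2:=\E h_\epsilon^2\to c^2$. Take $\epsilon$ so small that $t_0c_\epsilon<c$ and $t_0(1/q_\epsilon-1)<1/q-1$.

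For $t\in[0,t_0]$, define $\xi_t=\xi_t(x,\omega_0)$ as the solution of
\begin{equation}\label{eq:path}
x=\chi\Big\{\xi_t+b\theta+t\,h_\epsilon(\xi_t,\theta)+\sqrt{c^2-t^2c_\epsilon^2}\;\zeta\Big\}.
\end{equation}
Let $\rho_t$ be the function with $\rho_t(0,\omega_0)=0$ and $\rho_t'=\xi_t-\alpha x$. The derivative of the right side of \eqref{eq:path} in $\xi_t$ stays in a compact subset of $(0,\chi/q)=(0,1/\alpha)$. Hence all derivatives of $\xi_t$ in $(x,\omega_0)$ are bounded, and
\begin{equation}\label{eq:mono}
C^{-1}\le\rho_t''\le C,\qquad\partial_\zeta\rho_t'\le-C^{-1}.
\end{equation}
Until Section~\ref{sec:end}, constants may depend on $t_0$ and $\epsilon$.

To track five statistics, we perturb the problem by a small $u\in\R^5$. In \eqref{eq:reg} use the matrix $S+u_5\Sigma$, the function $f+u_4\psi$, and the penalty
\[
\rho_{t,u}=\rho_t+u_1\xi_t\tanh\zeta+u_2\xi_t\theta+u_3\sqrt{1+\xi_t^2}.
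\]
These problems are regular, with a common constant, for $u$ in a fixed ball. Let $p_m(t,u)$ be given by Lemma~\ref{lem:cav}, and put $p^*=(\alpha,\beta,\gamma)$.

Let $\Phi_m(t,u)$ be the expected minimum of \eqref{eq:reg}, divided by $N$. Let $\Psi(t,u,p)$ be the expected minimum of \eqref{eq:scalar} with penalty $\rho_{t,u}$. The function $\Psi$ is smooth, since the derivatives of the scalar minimizer grow polynomially in $(Z,\omega_0)$. The envelope theorem and Lemma~\ref{lem:cav} give, uniformly in $(t,u)$,
\begin{equation}\label{eq:env}
\partial_t\Phi_m=\partial_t\Psi(t,u,p_m)+o(1),\qquad\partial_{u_i}\Phi_m=\partial_{u_i}\Psi(t,u,p_m)+o(1)\quad(i\le3).
\end{equation}
Each of the five perturbations has a gradient in $X$ of expected squared norm $O(N)$. By strong convexity, $\nabla_u^2\Phi_m$ is bounded. The gradient $\nabla_u\Phi_m$ is bounded too.

\subsection{The quadratic endpoint}
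At $t=0$ and $u=0$ we have $\rho_0'=ax-b\theta-c\zeta$. Let $H\in\S^m$ have zero diagonal and entries $\zeta_e$. Define $K^\circ$ through the link
\[
aK^\circ+f'(K^\circ)=dI+(b\Theta+cH)/\sqrt m-S .
\]
The inverse of $k\mapsto ak+f'(k)$ agrees with $\varphi_a$ on the spectrum of $d+b\sT+c\sg-\sS$. By (A5), $K^\circ$ converges to $\kk$, jointly with the other matrices.

The gradient of $\mathcal E$ at $\sqrt mK^\circ$ is the diagonal matrix $\sqrt m\,(dI-a\,{\rm diag}K^\circ)$. Each $K^\circ_{ii}$ has variance $O(1/m)$, and its mean tends to $\tau(\kk)=d/a$. So this gradient has expected squared norm $o(N)$. By strong convexity, the minimizer satisfies $\E\|K-K^\circ\|_F^2=o(m)$. It therefore has the two spectral limits in Proposition~\ref{prop:f}, and
\[
\E X_e\zeta_e\to\tau(\kk\sg),\qquad\E X_e\Theta_e\to\tau(\kk\sT),\qquad\E X_e^2\to\tau(\kk^2)-\tau(\kk)^2 .
\]
On the other hand, here $x_p=\{(b+p_2)\theta+p_3Z+c\zeta\}/(a+p_1)$. Comparing these three moments in turn with \eqref{eq:match} gives
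\begin{equation}\label{eq:start}
p_m(0,0)\to p^* .
\end{equation}

\subsection{Nothing moves along the path}
\begin{lem}\label{lem:const}
We have $p_m(t_0,0)\to p^*$, and $\partial_{u_i}\Phi_m(t_0,0)-\partial_{u_i}\Phi_m(0,0)\to0$ for $i=4,5$.
\end{lem}

\begin{proof}
Put $\Delta_m(t,u)=\Phi_m(t,u)-\Psi(t,u,p^*)$. At $u=0$ and $p=p^*$, the scalar minimizer is \eqref{eq:path} with $\xi_t=\beta\theta+\gamma Z$. By the choice of $h_\epsilon$, the vector
\[
\nabla_p\Psi(t,0,p^*)=\big(\tfrac12\E x_{p^*}^2,\ -\E x_{p^*}\theta,\ -\E x_{p^*}Z\big)
\]
does not depend on $t$. So $\nabla_p\partial_t\Psi(t,0,p^*)=0$. Taylor's formula and \eqref{eq:env} give
\begin{equation}\label{eq:quad}
|\partial_t\Delta_m(t,u)|\le C\big(|u|^2+|p_m(t,u)-p^*|^2\big)+o(1).
\end{equation}

We next show that the first three statistics identify $p$. At $u=0$, the scalar minimizer satisfies $\xi_t=p_2\theta+p_3Z+(\alpha-p_1)x_p$. Therefore
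\begin{align*}
\partial_{u_1}\Psi&=(\alpha-p_1)\,\E(x_p\tanh\zeta),\\
\partial_{u_2}\Psi&=p_2v+O(|p_1-\alpha|),\\
\partial_{u_3}\Psi&=\E\sqrt{1+(\beta\theta+p_3Z)^2}+O(|p_1-\alpha|+|p_2-\beta|).
\end{align*}
By \eqref{eq:mono}, $\partial_\zeta x_p\ge C^{-1}$, and so $\E(x_p\tanh\zeta)\ge C^{-1}$. The expectation in the last line is strictly increasing in $p_3\ge0$, with positive derivative at $\gamma$. Hence, on the compact range of $p_m$,
\[
|p-p^*|\le C\sum_{i\le3}\big|\partial_{u_i}\Psi(t,0,p)-\partial_{u_i}\Psi(t,0,p^*)\big| .
\]
Using \eqref{eq:env} and the bound on $\nabla_u^2\Delta_m$, we obtain
\begin{equation}\label{eq:ident}
|p_m(t,u)-p^*|\le C\Big(|u|+\sum_{i\le3}|\partial_{u_i}\Delta_m(t,0)|\Big)+o(1).
\end{equation}

By \eqref{eq:env} and \eqref{eq:start}, $\partial_{u_i}\Delta_m(0,0)\to0$ for $i\le3$. Define the bounded function
\[
\Omega(t)=\limsup_m\ \sup_{t'\le t}|\nabla_u\Delta_m(t',0)-\nabla_u\Delta_m(0,0)| .
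\]
Suppose that $\Omega(t_1)=0$. Let $t_2=\min(t_1+\varsigma,t_0)$ and $\Omega=\Omega(t_2)$. For $t\in[t_1,t_2]$, the function $g(u)=\Delta_m(t,u)-\Delta_m(t_1,u)$ has bounded Hessian. By \eqref{eq:quad} and \eqref{eq:ident},
\[
|g(u)|\le C\varsigma(|u|^2+\Omega^2)+o(1).
\]
For every small radius $r>0$ it follows that
\[
|\nabla g(0)|\le Cr+C\varsigma(r^2+\Omega^2)/r+o(1).
\]
If $\Omega>0$, the choice $r=\sqrt\varsigma\,\Omega$ gives $\Omega\le C\sqrt\varsigma\,\Omega$. This is impossible once $\varsigma$ is below a constant that does not depend on $t_1$. Starting from $t_1=0$, finitely many steps give $\Omega(t_0)=0$. Together with \eqref{eq:ident}, this proves the lemma.
\end{proof}

\subsection{The other endpoint}\label{sec:end}
\begin{proof}[Proof of Proposition~\ref{prop:f}]
Let $X$ be the minimizer at $(t,u)=(t_0,0)$. Let $Y$ have zero diagonal and entries $\rho'_{t_0}(X_e,\omega_e)$. By Lemma~\ref{lem:const}, $X/\sqrt m$ has the two stated spectral limits. Moreover, with $\xi_e=\alpha X_e+Y_e$, the pair $(\omega_e,\xi_e)$ converges in law to $(\omega_0,\beta\theta+\gamma Z)$.

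Define $X'_e=\st(\xi_e)/\alpha$ and $Y'_e=\xi_e-\alpha X'_e$, keeping the diagonals of $X$ and $Y$. Then $(\Theta_e,X'_e,Y'_e)$ converges in law to $(\theta,x,y)$. By \eqref{eq:path},
\[
\tfrac1N\E|X-X'|^2\;\to\;\chi^2\big\{\E(t_0h_\epsilon-h)^2+c^2-t_0^2c_\epsilon^2\big\}.
\]
The right side is arbitrarily small if $t_0$ is close to one and $\epsilon$ is small.

By \eqref{eq:soft}, $Y'$ is a subgradient of the $\ell_1$ penalty at $X'$. We have $\sqrt m\{S+f'(X/\sqrt m)\}+Y=0$. So $(X',Y')$ satisfies the optimality condition for $K^f$ up to an error of norm $C|X-X'|$. Strong convexity yields
\[
|X^f-X'|+|Y^f-Y'|\le C|X-X'| .
\]
These last constants depend only on $f$ and $\alpha$. Let $m\to\infty$, then $\epsilon\to0$, and then $t_0\to1$.
\end{proof}

\section{Returning to the log-determinant}\label{sec:remove}

It remains to compare $\widehat K$ with $K^f$. This needs care, because the objective in \eqref{eq:glasso} is not uniformly strongly convex. A few large eigenvalues could change all the entries while costing little in the log-determinant. The next lemma lets us exclude such an effect.

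\begin{lem}\label{lem:pis}
Let $\varepsilon,T>0$ be fixed.
\begin{enumerate}
\item[(a)] Let $M$ be an equivariant symmetric matrix such that $\sqrt mM$ is $C$-Lipschitz in $\omega$ and $\E\|M\|_F^2=o(m)$. Let $M^T$ have zero diagonal and the entries $M_e$ clipped to $[-T/\sqrt m,T/\sqrt m]$. Then $\E\|M-M^T\|_\op\to0$.
\item[(b)] Let the vector $w=(w_e)$ be $C$-Lipschitz in $\omega$. Then, with $C'$ depending only on $C$,
\[
\E\sup_{\|\Delta\|_*\le\varepsilon m^{3/2}}\ \sum_e(\E w_e-w_e)\min(|\Delta_e|,1)\le C'\varepsilon m^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) The Euclidean norm of each row of $\sqrt mM$ is Lipschitz, and its mean is $o(\sqrt m)$. By (A2), the largest of these norms also has mean $o(\sqrt m)$. This gives $\E\max_i|M_{ii}|\to0$. It also shows that the graph $\{e:\sqrt m|M_e|>T\}$ has maximum degree $d_{\max}$ with $\E\sqrt{d_{\max}}=o(\sqrt m)$.

The off-diagonal part of $\sqrt m(M-M^T)$ is centred, by equivariance. Its derivative in $\omega$ has norm at most $C$ and is supported on this graph. By (A2), its expected operator norm is at most a constant times that of a symmetric matrix with independent standard Gaussian entries on the graph. By (A4), the latter is at most $C(\E\sqrt{d_{\max}}+\sqrt{\log m})=o(\sqrt m)$.

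(b) By (A2), we may replace $\E w-w$ by a constant multiple of a standard Gaussian vector $\Xi$. The function $\min(|\cdot|,1)$ is $1$-Lipschitz. By the Sudakov--Fernique inequality, the expected supremum is then at most a constant times that of $\sum_e\Xi_e\Delta_e$. Viewing $\Xi$ as a symmetric matrix with zero diagonal, the latter is at most $\varepsilon m^{3/2}\,\E\|\Xi\|_\op\le C\varepsilon m^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Obtain $K'$ from $K^f$ by clipping its eigenvalues to $I$, and put
\[
M=K'^{-1}+f'(K^f)=K'^{-1}-S-L^f .
\]
Both $M$ and $K'-K^f$ are Lipschitz spectral functions of $K^f$ that vanish on $I$. Apply Proposition~\ref{prop:f} to a function $\psi\ge{\rm dist}(\cdot,I)^2$ that vanishes on the spectrum of $\kk$. This gives
\begin{equation}\label{eq:small}
\E\|M\|_F^2+\E\|K'-K^f\|_F^2=o(m).
\end{equation}
We now work on the event where $S=S_n$ and $\Sigma=\Sigma_0$.

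\emph{Three nonnegative terms.} Pair the identity $K'^{-1}-\widehat K^{-1}=M+L^f-\widehat L$ with $\widehat K-K'$. Both $\widehat L$ and $L^f$ have Frobenius norm at most $\lambda\sqrt m$. So \eqref{eq:small} gives
\begin{equation}\label{eq:three}
\mathcal D_0+\mathcal D_1+\mathcal D_2=\tr(\widehat KM)+o_P(m),
\end{equation}
where
\begin{align*}
\mathcal D_0&=\tr\{(\widehat K-K')(K'^{-1}-\widehat K^{-1})\}=\sum_i(\mu_i+\mu_i^{-1}-2),\\
\mathcal D_1&=\tr\{\widehat K(\widehat L-L^f)\}\ge\frac2m\sum_e|\widehat X_e|(\lambda-|Y_e^f|),\\
\mathcal D_2&=\tr\{K^f(L^f-\widehat L)\}=\frac2m\sum_e|X^f_e|\,|Y^f_e-\widehat Y_e| .
\end{align*}
Here $\mu_i$ are the eigenvalues of $K'^{-1/2}\widehat KK'^{-1/2}$, and the last two lines use \eqref{eq:kkt}. The same conditions give
\begin{equation}\label{eq:l1}
\frac\lambda{\sqrt m}\sum_{i\ne j}|\widehat K_{ij}|=\tr(\widehat K\widehat L)=m-\tr(\widehat KS)\le m .
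\end{equation}
Split $M$ as $(M-M^T)+M^T$. By Lemma~\ref{lem:pis}(a) and \eqref{eq:l1}, for every $T>0$,
\[
\tr(\widehat KM)\le o_P(1)\tr\widehat K+Tm/\lambda .
\]
Since $\mathcal D_0\ge\tr\widehat K/k_+-2m$, equation \eqref{eq:three} first shows that $\tr\widehat K=O_P(m)$. As $T$ is arbitrary, it then shows that $\mathcal D_0,\mathcal D_1,\mathcal D_2$ are all $o_P(m)$.

\emph{The spectrum.} By the Cauchy--Schwarz inequality,
\[
\sum_i|\mu_i^{\pm1}-1|\le\sqrt{\mathcal D_0(\mathcal D_0+2m)}=o_P(m).
\]
The spectrum of $K'$ lies in $I$, and $|\log\mu|\le|\mu-1|+|\mu^{-1}-1|$. Hence
\begin{equation}\label{eq:nuc}
\|\widehat K-K'\|_*+\|\widehat K^{-1}-K'^{-1}\|_*+|\log\det\widehat K-\log\det K'|=o_P(m).
\end{equation}
For Lipschitz $\psi$, the statistics $\frac1m\tr\psi(K')$ and $\frac1m\tr(\Sigma K')$ are $O(1/m)$-Lipschitz in $\omega$. So they concentrate at their means, whose limits follow from Proposition~\ref{prop:f} and \eqref{eq:small}. The $\ell_1$ distance between ordered spectra is at most the nuclear distance between the matrices. Thus \eqref{eq:nuc} proves (b) and (c).

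\emph{The entries.} By \eqref{eq:small} and \eqref{eq:nuc}, both $\widehat X-X^f$ and $\widehat Y-Y^f$ have nuclear norm $o_P(m^{3/2})$. For the first, take $w_e=\lambda-|Y_e^f|$, which vanishes wherever $X^f_e\ne0$. For the second, take $w_e=|X^f_e|$. In both cases the bounds on $\mathcal D_1$ and $\mathcal D_2$ give
\[
\sum_ew_e\min(|\Delta_e|,1)=o_P(m^2),
\]
where $\Delta$ is the corresponding difference. The mean $\E w_e$ does not depend on $e$. It tends to $\lambda-\E|y|>0$ in the first case and to $\E|x|>0$ in the second. Lemma~\ref{lem:pis}(b) therefore gives
\[
\frac1N\sum_e\big\{\min(|\widehat X_e-X^f_e|,1)+\min(|\widehat Y_e-Y^f_e|,1)\big\}\to0\quad\text{in probability.}
\]
Averages of a Lipschitz function of $(\Theta_e,X^f_e,Y^f_e)$ are $O(N^{-1/2})$-Lipschitz in $\omega$, so they concentrate. Proposition~\ref{prop:f} now proves (a) for bounded $\psi$.

Finally, \eqref{eq:small}, \eqref{eq:l1} and \eqref{eq:nuc} show that
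\[
\tr(\widehat K\widehat L)=m-\tr(K'S)+o_P(m)=\tr(K^fL^f)+o_P(m).
\]
This says that $\frac1N\sum_e|\widehat X_e|$ has the same limit $\E|x|$ as $\frac1N\sum_e|X^f_e|$. Weak convergence together with convergence of the first absolute moment gives uniform integrability. As $\Theta_e$ and $\widehat Y_e$ are bounded, (a) extends to functions of linear growth.
\end{proof}

\section{Discussion}\label{sec:disc}

We have determined the limit of the graphical lasso in the proportional regime by matching a spectral description with an entrywise one. We close with three questions that the present argument does not settle.

\medskip\noindent\textit{Extreme eigenvalues.} Theorem~\ref{th:main} does not exclude $o(m)$ outlying eigenvalues of $\widehat K$. For this reason it gives the Kullback--Leibler loss and the entrywise $\ell_1$ loss, but not the Frobenius or operator norm loss. A bound on $\|\widehat K\|_\op$ would give the Frobenius loss through \eqref{eq:nuc}.

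\medskip\noindent\textit{Structured graphs.} Assumption 1 makes all pairs of variables exchangeable, and this is why finitely many parameters suffice. For a deterministic $K_0$ with hubs or blocks, the Gaussian field of Lemma~\ref{lem:cav} should vary from pair to pair. We do not treat this case.

\medskip\noindent\textit{Other entropic links.} Lemma~\ref{lem:cav} holds for general spectral functions $f$ and general smooth convex penalties. The log-determinant and the $\ell_1$ norm enter mainly through Proposition~\ref{prop:match} and Section~\ref{sec:remove}. It would be interesting to extend these steps to the other Bregman estimators of \cite{Z}, such as those based on the matrix logarithm.

\appendix
\section{Spectral functions and Gaussian inequalities}\label{app}

\noindent\textbf{(A1) Spectral functions.} A Lipschitz function $\phi:\R\to\R$ acts on $\S^m$ with the same Lipschitz constant in Frobenius norm. In an eigenbasis of $A$, the first two derivatives of $A\mapsto\phi(A)$ are given by the first and second divided differences of $\phi$ (the Daleckii--Krein formulas). Bounding these entry by entry gives
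\[
\|\nabla^2\phi(A)[B,B']\|_F\le\|\phi''\|_\infty\|B\|_F\|B'\|_F .
\]
The matrix $\phi_2(G^\top G/n)$ is a diagonal block of the function $z\mapsto\phi_2(z^2)$ applied to $n^{-1/2}\left(\begin{smallmatrix}0&G^\top\\G&0\end{smallmatrix}\right)$. The factors of $S$ and $\Sigma$ are bounded in operator norm. So the product and chain rules give \eqref{eq:flat}.

For $\kk,\mathsf l\in\mathcal H$, the spectral theorem gives a probability measure on $\R^2$ under which $\phi\otimes\psi$ has integral $\tau(\phi(\kk)\psi(\mathsf l))$. Integrating the scalar Fenchel--Young inequality shows that $\tau(\phi(\kk))+\tau(\phi^*(\mathsf l))\ge\tau(\kk\mathsf l)$ for convex $\phi$. For $\phi=-\log$, equality holds exactly when $\mathsf l=-\kk^{-1}$. This gives the properties of $-\tau(\log\kk)$ used in Section~\ref{sec:limit}.

\medskip\noindent\textbf{(A2) Pisier's inequality} \cite[Theorem~2.2]{Pi}. Let $w$ be a Lipschitz vector-valued function of a standard Gaussian vector $\omega$, and let $\tilde\omega$ be an independent copy. For every convex $\Phi$,
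\[
\E\Phi(w-\E w)\le\E\Phi\big(\tfrac\pi2\nabla w(\omega)\tilde\omega\big).
\]
Given $\omega$, the argument on the right is Gaussian. By Jensen's inequality, it can be replaced by any centred Gaussian vector with a larger covariance. For scalar $w$, this gives sub-Gaussian tails and the bound $\|w-\E w\|_{L^j}\le C\sqrt j\,\||\nabla w|\|_{L^j}$ for $j\ge2$.

\medskip\noindent\textbf{(A3) The second order Poincar\'e inequality} \cite[Theorem~2.2]{Ch}. Let $Q(\omega)$ be twice continuously differentiable, with variance $\sigma^2>0$. Its total variation distance from the Gaussian law with the same mean and variance is at most
\[
2\sqrt5\,\sigma^{-2}\,(\E|\nabla Q|^4)^{1/4}(\E\|\nabla^2Q\|_\op^4)^{1/4}.
\]

\medskip\noindent\textbf{(A4) Norms of Gaussian matrices} \cite[Theorem~1.1]{BvH}. A symmetric matrix with independent standard Gaussian entries on the edges of a graph of maximum degree $d_{\max}$ on $m$ vertices, and zeros elsewhere, has expected operator norm at most $C(\sqrt{d_{\max}}+\sqrt{\log m})$.

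\medskip\noindent\textbf{(A5) Asymptotic freeness} \cite{AGZ}. The independent matrices $\Theta/\sqrt m$, $H/\sqrt m$ and $G^\top G/n$ converge jointly, in expected normalized traces, to the free elements $\sT,\sg,\mathsf w$. Their operator norms converge in probability to the upper edges of the limiting laws. If $\mathsf u=\mathsf u_0+c\sg$ with $\mathsf u_0$ bounded and free from $\sg$, if $\nu$ is the law of $\mathsf u$, and if $\phi$ is smooth, then
\[
\tau(\sg\,\phi(\mathsf u))=c\iint\frac{\phi(z)-\phi(z')}{z-z'}\,d\nu(z)\,d\nu(z').
\]

\end{document}
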